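# The critical field of a type-I superconductor of arbitrary shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the first critical field of a smooth three-dimensional type-I superconductor in the Ginzburg–Landau model, for every fixed $\kappa<1/\sqrt2$, as the penetration depth tends to zero. It is given by an explicit nonlocal quantity computed from one exterior Neumann problem. Below this field every minimizer is free of zeros and converges uniformly, apart from an explicit boundary layer, to the limiting London solution. Above it a positive fraction of the sample is normal. We also show that on a sample of any genus, the persistent currents of London theory are realized by local minimizers whenever the surface field is below $H_c$.

## 1. Introduction

Epstein and Rachh [1] solve the London equations for a type-I superconductor of arbitrary shape and genus. They note that real penetration depths are very small, and that the model is restricted to fields "below the critical level". The London equations are linear and cannot locate this level. We locate it, and justify the London description below it, starting from the Ginzburg–Landau energy.

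### 1.1 Setting

Let $\Omega\subset\mathbb R^3$ be a bounded domain with smooth connected boundary $\Gamma$ of genus $g$. Let $n$ be the outward normal and $\Omega^+$ the exterior. The applied field $B^{\rm in}=\operatorname{curl}A^{\rm in}$ is smooth, bounded and Lipschitz on $\mathbb R^3$, and equals a gradient $\nabla\varphi^{\rm in}$ near $\overline\Omega$. The energy is

$$
G_\lambda(\psi,A)=\int_\Omega|\lambda\nabla\psi-i\lambda^{-1}A\psi|^2+H_c^2(1-|\psi|^2)^2+\int_{\mathbb R^3}|B-B^{\rm in}|^2,\qquad B=\operatorname{curl}A,
$$

for $\psi\in H^1(\Omega;\mathbb C)$ and $A-A^{\rm in}\in\dot H^1(\mathbb R^3)$. Here $\lambda$ is the penetration depth and $H_c=\kappa/\sqrt2$. We fix $0<\kappa<1/\sqrt2$, which is the whole type-I range, and abbreviate $c=H_c<\frac12$. Freezing $|\psi|=1$ gives the London equations $\operatorname{curl}B=J$, $\operatorname{curl}J=-\lambda^{-2}B$ in $\Omega$.

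Given currents $I\in\mathbb R^g$, let $B_0$ be the limiting London field [2]. It vanishes in $\Omega$, and in $\Omega^+$ it is the unique solution of

$$
\operatorname{div}B_0=0,\quad \operatorname{curl}(B_0-B^{\rm in})=0,\quad B_0\cdot n|_\Gamma=0,\quad B_0-B^{\rm in}\in L^2
$$

with circulations $I_1,\dots,I_g$ on the $g$ basic cycles of $\Gamma$ that bound in $\Omega$. On $\Gamma$, $B_0$ means the exterior trace.

When $I=0$ we have $B_0=B^{\rm in}+\nabla\varphi^+$, where $\varphi^+$ solves an exterior Neumann problem. Put $\varphi=(\varphi^{\rm in}+\varphi^+)|_\Gamma$ and

$$
M=\sup_{x\ne y\in\Gamma}\frac{|\varphi(x)-\varphi(y)|}{d_\Omega(x,y)},
$$

where $d_\Omega$ is the infimum of the lengths of paths through $\Omega$. Letting $y\to x$ gives $M\ge\max_\Gamma|B_0|$.

### 1.2 Previous results

- **London theory.** Epstein, Rachh and Wang [2] proved convergence to $B_0$ as $\lambda\to0$, with an approximation accurate to $O(\lambda^{1-\varepsilon})$ in $L^2$.
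- **Type II.** In three dimensions the first critical field is known in the limit $\kappa\to\infty$, by Baldo–Jerrard–Orlandi–Soner [3], Román [4] and Román–Sandier–Serfaty [5]. See [6] for recent work on metastability in that limit. Our $M$ is a type-I counterpart of their maximal ratio of flux to length.
- **Type I.** Bolley and Helffer [7] studied the one-dimensional problem. For a periodic slab in a transverse field, energy scaling laws for the intermediate state were proved in [8] for a sharp-interface model, and by Conti, Otto and Serfaty [9] for the full functional.
- **Persistent currents.** Jimbo–Morita and Rubinstein–Sternberg [10] constructed stable solutions in a fixed homotopy class when the coefficient of the potential is large. Currents of the size considered here have winding numbers of order $\lambda^{-2}$.

The textbook criterion for the Meissner state is $\max_\Gamma|B_0|<H_c$; for currents this is Silsbee's rule [11]. To my knowledge, the first critical field had not been determined rigorously for any bounded three-dimensional type-I sample in this limit, even a ball.

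### 1.3 Results

The boundary layer is described by the half-line problem

$$
f''=\alpha^2f-2c^2f(1-f^2),\quad \alpha''=f^2\alpha,\quad f'(0)=0,\quad\alpha'(0)=-h,\quad (f,\alpha)(\infty)=(1,0).\tag{1}
$$

Lemma 4 constructs solutions $(f_h,\alpha_h)$ for $0\le h\le c$. Put $\ell_h=\alpha_h/h$. Then $\ell_0(t)=e^{-t}$ is the London profile, and $1\le\ell_h(0)\le3/\sqrt7$.

Let $d$ be the distance to $\Gamma$, let $\pi$ be a nearest point, and put $h=|B_0\circ\pi|$. Let $U$ be the decaying harmonic function in $\Omega^+$ with $\partial_nU=-\operatorname{div}_\Gamma(\ell_h(0)B_0)$. The *Meissner estimates* are

$$
\begin{gathered}
|\psi|^2\ge\tfrac34,\qquad \big||\psi|-f_h(d/\lambda)\big|+\big|B+\ell_h'(d/\lambda)\,B_0\circ\pi\big|\le C\lambda^s\quad\text{in }\Omega,\\
\|B-B_0\|_{L^\infty(\Omega^+)}\le C\lambda^s,\qquad \|B-B_0-\lambda\nabla U\|_{L^2(\Omega^+)}\le C\lambda^{3/2},
\end{gathered}\tag{2}
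$$

with $C,s>0$ independent of $\lambda$.

**Theorem 1 (critical field).** *Take $I=0$.*

*(a) If $M<H_c$, then for small $\lambda$ every minimizer of $G_\lambda$ satisfies (2). If $g=0$, the minimizer is unique up to gauge.*

*(b) If $M>H_c$, there is $\eta>0$ such that for small $\lambda$ every minimizer satisfies $|\{|\psi|<\frac12\}|\ge\eta$ and $\int_\Omega|B|\ge\eta$.*

The constants in the proof of (a) are uniform over the applied fields $rB^{\rm in}$, $0\le r\le1$. Let $H_{c_1}(\lambda)$ be the infimum of the $r>0$ for which some minimizer in the field $rB^{\rm in}$ has $\inf|\psi|<\frac12$. For $M>0$ the theorem gives

$$
\boxed{\ \lim_{\lambda\to0}H_{c_1}(\lambda)=H_c/M.\ }
$$

**Theorem 2 (persistent currents and metastability).** *Let $I\in\mathbb R^g$ and suppose $\max_\Gamma|B_0|<H_c$. For small $\lambda$ there is a solution $(\psi,A)$ of the Ginzburg–Landau equations satisfying (2). It minimizes $G_\lambda$ among all $(\psi',A')$ such that $|\psi'|\ge\frac12$ and $\psi'/\psi$ has a single-valued $H^1$ phase. This class contains all pairs with $\|\psi'-\psi\|_\infty\le\frac14$.*

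So the textbook criterion guarantees local stability, while the ground state is governed by $M$. The two thresholds can differ by an arbitrarily large factor, even for convex bodies in a uniform field (§6). Between them the Meissner state is a local but not a global minimizer. This is a rigorous form of the geometric barrier seen in experiments [12]. We do not treat the case $M=H_c$ or the superheating field.

Part (b) of Theorem 1 follows from a description valid for every applied field. On divergence-free $B$ with $B-B^{\rm in}\in L^2$, define the classical Peierls–London energy of the intermediate state,

$$
\mathcal G(B)=\int_{\mathbb R^3}|B-B^{\rm in}|^2+\int_\Omega\big(c^2-(c-|B|)_+^2\big).
$$

**Theorem 3.** *As $\lambda\to0$, $\min G_\lambda\to\min\mathcal G$. Any sequence of minimizers has a subsequence along which $B-B_*\rightharpoonup0$ in $L^2$, where $B_*$ minimizes $\mathcal G$, and $\mathbf 1_{\{|\psi|<1/2\}}\rightharpoonup\min(1,|B_*|/H_c)$ in $L^2(\Omega)$.*

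The main work is in Theorems 1(a) and 2, where even a single normal region of size $\lambda$ must be excluded. We combine the splitting of Lassoued and Mironescu [13] with Bogomolny's identity [14], used for type-I slabs in [9]. The resulting density need not be positive in the boundary layer. A further divergence term (Lemma 5) makes it pointwise positive all the way up to $H_c$. Widman's hole-filling [15] then gives uniform estimates.

## 2. The boundary layer

Put $m=2c\in(0,1)$. For a solution of (1) write

$$
f_0=f(0),\qquad\beta=-\alpha',\qquad\tau=\int_0^tf,\qquad E=e^{-\tau},\qquad y=e^{-m\tau}.
$$

**Lemma 4.** *There are solutions of (1) for $0\le h\le c$ such that $f_h-1$ and $\ell_h$ are smooth functions of $(h^2,t)$. They and their derivatives are $O(e^{-\delta t})$ for some $\delta>0$, uniformly in $h$. Moreover*

$$
\tfrac79\le f^2\le1,\qquad E\le-\ell'\le1,\qquad \frac{1-f^4}{f}\le\varepsilon my,\quad\text{where }\varepsilon=\frac8{3(4-m^2)}<1.\tag{3}
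$$

*Proof.* **A priori bounds.** Consider a solution with $0<h\le c$, $(f-1,\alpha)\in H^2$ and $f\ge\sqrt3/2$. The maximum principle gives $f\le1$. Since $\alpha\alpha'$ increases strictly to $0$, we have $\alpha,\beta>0$, and both decrease.

Also $f'\ge0$. Otherwise $f'<0$ on a maximal interval $(t_1,t_2)$, which is bounded because $f\le f(\infty)$. Then $f''(t_1)\le0\le f''(t_2)$, although $f''/f=\alpha^2-2c^2(1-f^2)$ decreases strictly there.

Now $(\beta^2-f^2\alpha^2)'=-2ff'\alpha^2\le0$, so $\beta\ge f\alpha$. Hence $\alpha_\tau\le-\alpha$ and $\beta_\tau\ge-\beta$, which give

$$
\alpha\le hE/f_0,\qquad hE\le\beta\le h.\tag{4}
$$

Set $v=1-f^2$ and $Z=cv-f'$. By (1),

$$
Z_\tau=mZ-\alpha^2,\qquad v_\tau=-mv+2Z,\qquad v(0)=2Z(0)/m.
$$

Integrating the first equation from infinity gives $Z\le c^2E^2/((2+m)f_0^2)$. Therefore

$$
f_0^2(1-f_0^2)\le\frac m{2(2+m)}\le\frac16,\qquad v\le\frac{my}{f_0^2(4-m^2)}.
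$$

The first bound and $f_0^2\ge\frac34$ force $f_0^2>\frac79$. The second gives the last inequality in (3), because $(1+f_0^2)/f_0^3<\frac83$. The stated bounds on $\ell_h(0)$ follow from (4) and $\alpha(0)=\int\beta$.

**Nondegeneracy.** Since $f'(0)=0$, the quadratic form of the linearization of (1) is

$$
\int(\xi'-\xi f'/f)^2+4c^2\|f\xi\|_2^2+N^2+4\int f\alpha\xi\eta,\qquad N^2=\int\eta'^2+f^2\eta^2.
$$

We have $\|\eta\|_\infty^2\le N^2/f_0$, and $\|\alpha\|_2^2\le c^2/(2f_0^3)$ by (4). So the last term is at most $(\sqrt2f_0^2)^{-1}(N^2+4c^2\|f\xi\|_2^2)$ in absolute value, and $(\sqrt2f_0^2)^{-1}<0.91$. The form is thus uniformly coercive on $L^2$. The linearized operator has bounded coefficients, so the form is also uniformly coercive on $H^1$.

**Continuation.** Conjugation by $e^{\delta t}$ changes the form by $O(\delta)$. For small $\delta$, the linearized boundary value problem therefore has a uniformly bounded inverse with values in $e^{-\delta t}H^2$.

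The implicit function theorem gives an analytic branch through $(1,0)$ at $h=0$, with bounded $h$-derivative. The condition $f^2\ge\frac34$ improves itself to $f^2>\frac79$, so the branch continues up to $h=c$. By local uniqueness $f$ is even in $h$ and $\alpha$ is odd. Hence $f$ and $\alpha/h$ are analytic in $h^2$. The equations control the higher $t$-derivatives. ∎

The next inequality is the key to reaching the sharp threshold.

**Lemma 5.** *Put*

$$
w=c(1-E),\qquad p=\tfrac14f^4-w^2,\qquad q=c^2f^4-w^2,\qquad P=-c^2(y-E).
$$

*Then $P(0)=0$, $p\ge0$, $q+P'\ge0$, and $P^2\le p\,(q+P')$.*

*Proof.* Let $k=1/m-1>0$, so that $E=y^{k+1}$. By (3), $q\ge c^2f(2E-E^2-\varepsilon my)$. Since $P'=c^2f(my-E)$,

$$
q+P'\ge c^2f\,[E(1-E)+(1-\varepsilon)my].
$$

Next, $p=c^2k(k+2)f^4+q\ge c^2f[k(k+2)f^3-(my-E)]$. Maximizing in $y$ gives

$$
my-E\le k(k+1)^{-2-2/k}\le k/e^2\le k(k+2)/(2e^2).
$$

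As $\frac79\big((\frac79)^{3/2}-\frac1{2e^2}\big)>\frac9{20}$, we get $pf\ge c^2\Lambda$ with $\Lambda=\frac9{20}k(k+2)$. It remains to prove

$$
(y-E)^2\le\Lambda E(1-E)+\Lambda(1-\varepsilon)my.\tag{5}
$$

*Case $k\le1$.* Put $z=\sqrt E$. Bernoulli's inequality gives

$$
y-E=z(z^{2m-1}-z)\le2(1-m)z(1-z).
$$

So $(y-E)^2\le4(1-m)^2E(1-E)$. Finally $4(1-m)^2\le\min(k,4k^2)\le\Lambda$, as one sees by separating $k\ge\frac29$ and $k\le\frac29$.

For $k\ge1$ we have $1-\varepsilon\ge\frac{13}{45}$, so $\Lambda(1-\varepsilon)m\ge L:=\frac{k(k+2)}{8(k+1)}$.

*Case $1\le k\le6$.* Bernoulli's inequality for $(2y)^k$ gives

$$
y^2\le\frac{2^{k-1}}kE+\frac{k-1}{2k}\,y.
$$

On this interval $2^{k-1}\le k^2$, by concavity of $2\log k-(k-1)\log2$. So the first coefficient is at most $k\le\Lambda$. The second is at most $L$, since $k^3-2k^2+4>0$. Now use $(y-E)^2=y^2(1-y^k)^2\le y^2(1-E)$.

*Case $k\ge6$.* Here $y-E=E^m-E\le1-m\le L$, so $(y-E)^2\le Ly$. ∎

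## 3. A positive density for the excess energy

### 3.1 An auxiliary field

**Lemma 6.** *If $\max_\Gamma|B_0|<c$, there is $H\in L^\infty(\Omega;\mathbb R^3)$ with*

$$
\|H\|_\infty<c,\qquad H=(D\pi)^TB_0\circ\pi\ \text{ near }\Gamma,\qquad K:=\operatorname{curl}H\in C_c^\infty(\Omega).
$$

*If $I=0$ and $M<c$, one can take $K=0$.*

*Proof.* The field $B_0$ defines a closed 1-form on $\Gamma$, so its pullback $(D\pi)^TB_0\circ\pi$ is curl-free near $\Gamma$. Cutting it off in a thin collar proves the first claim.

For the second, extend $\varphi$ by $\tilde\varphi(x)=\min_{y\in\Gamma}(\varphi(y)+Md_\Omega(x,y))$. Then $|\nabla\tilde\varphi|\le M$ and $|\tilde\varphi-\varphi\circ\pi|\le Md$. Choose $0\le\chi\le1$ with $\chi=0$ near $0$, $\chi(d)=1$ for $d\ge\eta$, and $d|\chi'(d)|\le\eta$. Then

$$
H=\nabla\big[(1-\chi(d))\,\varphi\circ\pi+\chi(d)\tilde\varphi\big]
$$

satisfies $|H|\le(1+C\eta)M$. Take $\eta$ small. ∎

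Fix such an $H$ and extend it by $B_0$ in $\Omega^+$. Extend $U$ smoothly into $\Omega$, and put $H_\lambda=H+\lambda\nabla U$. Then $H_\lambda-B^{\rm in}\in L^2$ and $\operatorname{curl}(H_\lambda-B^{\rm in})=K$ in $\mathbb R^3$. There is $\theta\in(0,1)$ with $|H_\lambda|\le\theta c$ in $\Omega$ for small $\lambda$.

**Until the end of §4 we measure lengths in units of $\lambda$**, keeping the same names for sets and fields. After $A$ is divided by $\lambda$, the energy $G=\lambda^{-3}G_\lambda$ has kinetic term $|\nabla_A\psi|^2$, where $\nabla_A=\nabla-iA$. The curvature of $\Gamma$ and the field $K=\operatorname{curl}H$ are now $O(\lambda)$. Write $t$ for the distance to $\Gamma$ and $\nu=\nabla t$.

Let $j(\psi,A)=\operatorname{Im}(\bar\psi\nabla_A\psi)$. Fix a smooth $\gamma$ with $\gamma(r)=1/r$ for $r\ge\frac14$, and define

$$
G^K=G-2\int_\Omega K\cdot\big(A+\gamma(|\psi|^2)j(\psi,A)\big).
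$$

Where $|\psi|\ge\frac12$, the bracket is the gradient of the phase of $\psi$. The extra term serves only to select the winding numbers. Since $\int(B-B^{\rm in})\cdot(H_\lambda-B^{\rm in})=\int K\cdot(A-A^{\rm in})$,

$$
G^K={\rm const}+\int_\Omega\Big[|\nabla_A\psi|^2+c^2(1-|\psi|^2)^2-2\gamma(|\psi|^2)K\cdot j(\psi,A)\Big]+\int_{\mathbb R^3}|B-H_\lambda|^2.\tag{6}
$$

Replacing $\psi$ by $\psi/|\psi|$ where $|\psi|>1$ lowers $G^K$. Also $|\gamma j|\le C|\nabla_A\psi|$. So the direct method in the Coulomb gauge gives minimizers, and all minimizers satisfy $|\psi|\le1$.

### 3.2 The approximate solution

Let $\mathbf h=B_0\circ\pi$ and $h=|\mathbf h|$. Let $\chi=\chi(\lambda t)$ be a cutoff equal to $1$ near $\Gamma$ and supported in the collar where $H$ is the pullback of $B_0$. In $\Omega$ define

$$
f=1+\chi\,(f_h(t)-1),\qquad A^*=\chi\,\ell_h(t)\,\nu\times\mathbf h,\qquad W=(1+\chi\,\ell_h'(t))H_\lambda .
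$$

Multiply the function $P$ of Lemma 5 by $\chi$ as well. On $\Gamma$ we have $\partial_nf=0$, $W=0$ and $P=0$.

Let $B^*=\operatorname{curl}A^*$ in $\Omega$ and $B^*=H_\lambda$ in $\Omega^+$. The Neumann condition for $U$ says exactly that the normal traces agree. So $\operatorname{div}B^*=0$ in $\mathbb R^3$.

Derivatives of $\mathbf h$, $\nu$ and $\chi$ are $O(\lambda)$, and $H_\lambda=\mathbf h+O(\lambda(1+t))$ in the collar. By (1) and Lemma 4, after decreasing $\delta$, the three residuals

$$
\begin{aligned}
r_1&=f\big(\Delta f-|A^*|^2f+2c^2f(1-f^2)\big),\\
r_2&=B^*-H_\lambda+W,\\
r_3&=\operatorname{curl}W-f^2A^*-K
\end{aligned}
$$

are $O(\lambda e^{-\delta t})$ in $\Omega$. Hence $\mathcal R=(|r_1|+|r_2|+|r_3|)\mathbf 1_\Omega$ satisfies

$$
\int\mathcal R^2\le C,\qquad\int_{\mathbb B(x,r)}\mathcal R^2\le C\lambda^2r^2\quad(r\ge1),\tag{7}
$$

where $\mathbb B(x,r)$ is a ball.

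### 3.3 The identity

Given $(\psi,A)$ with $|\psi|\le1$, put

$$
u=\psi/f,\quad a=A-A^*,\quad b=B-B^*,\quad\sigma=1-|u|^2,\quad j=j(u,a).
$$

Let $X=\nabla|u|$ and $Y=j/|u|$, with $Y=0$ where $u=0$. Direct differentiation gives

$$
|\nabla_au|^2=|X|^2+|Y|^2,\qquad\mu:=\operatorname{curl}j+b=2X\times Y+\sigma b.\tag{8}
$$

Define the excess density

$$
\mathcal E=\big(f^2|\nabla_au|^2+c^2f^4\sigma^2\big)\mathbf 1_\Omega+|b|^2.
$$

**Proposition 7.** *For small $\lambda$ and all $(\psi,A)$ with $|\psi|\le1$,*

$$
G^K(\psi,A)={\rm const}+\int_{\mathbb R^3}(Q+\mathcal L),
$$

*where $Q$ and $\mathcal L$ are local gauge-invariant densities satisfying, almost everywhere,*

$$
C^{-1}\mathcal E\le Q\le C\mathcal E,\qquad|\mathcal L|\le C\mathcal R\,\mathcal E^{1/2}.
$$

*Proof.* Expand (6) with $\psi=fu$. Integrate the term $-f\nabla f\cdot\nabla\sigma$ by parts, using $\partial_nf=0$. On the support of $K$ we have $f=1$ and $A^*=0$. The result is

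$$
G^K={\rm const}+\int\mathcal E+\int_\Omega\Big[r_1\sigma-2f^2A^*\cdot j+2(r_2-W)\cdot b-2\gamma(|u|^2)K\cdot j\Big].
$$

Substitute $f^2A^*=\operatorname{curl}W-K-r_3$ and use $\int\operatorname{curl}W\cdot j=\int W\cdot\operatorname{curl}j$. This holds for any bounded $W$ whose zero extension has curl in $L^2(\mathbb R^3)$. Indeed $j\in L^2$ and $\operatorname{curl}j\in L^1$, so one can localize $W$, translate it inward and mollify.

Finally add $\theta\int_\Omega\operatorname{div}(P\sigma^2\nu)=0$. We obtain the identity with $Q=|b|^2$ and $\mathcal L=0$ in $\Omega^+$, and in $\Omega$

$$
\begin{aligned}
Q&=\mathcal E-2W\cdot\mu+\theta\operatorname{div}(P\sigma^2\nu)+2(1-\gamma(|u|^2))K\cdot j,\\
\mathcal L&=r_1\sigma+2r_2\cdot b+2r_3\cdot j.
\end{aligned}
$$

The upper bounds are clear. The last term of $Q$ is $O(\lambda)\mathcal E$, because $|1-\gamma(|u|^2)|\le C|\sigma|$.

Where $\chi=1$, (3) gives $|W|\le\theta w$. Use (8) and minimize over $Y$ and $b$:

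$$
\mathcal E-\frac2\theta W\cdot\mu\ \ge\ \Big(f^2-\frac{4w^2}{f^2}\Big)|X|^2+q\sigma^2\ \ge\ p|\nabla\sigma|^2+q\sigma^2.
$$

The second step uses $p\ge0$ and $|\nabla\sigma|=2|u||X|\le2|X|/f$. Since $h$ is constant along normals,

$$
\operatorname{div}(P\sigma^2\nu)=2P\sigma\,\partial_\nu\sigma+(P'+O(\lambda))\sigma^2.
$$

By Lemma 5, $p|\nabla\sigma|^2+2P\sigma\partial_\nu\sigma+(q+P')\sigma^2\ge0$. Hence $Q\ge(1-\theta-C\lambda)\mathcal E$.

Where $\chi\ne1$, the quantities $f-1$, $P$, $P'$ are $O(\lambda)$ and $|W|\le\theta c$. The same bound then follows from $2c|\mu|\le|\nabla_au|^2+c^2\sigma^2+|b|^2$. ∎

## 4. Proofs of Theorems 1(a) and 2

**Proposition 8.** *For small $\lambda$, every minimizer of $G^K$ satisfies (2).*

*Proof.* **Step 1: $\int\mathcal E\le C$.** Choose an admissible $A$ with $\operatorname{curl}A=B^*$. Then $A-A^*$ is curl-free in $\Omega$.

In the original variables, fix $Z_1,\dots,Z_g\in C_c^\infty(\mathbb R^3;\mathbb R^3)$ that are curl-free in $\Omega$ and dual to a basis of $H_1(\Omega;\mathbb Z)$. Add to $A$ a combination of the fields $\lambda Z_i(\lambda x)$, with bounded coefficients, so that all periods of $A-A^*$ lie in $2\pi\mathbb Z$. Then $A-A^*=\nabla\vartheta$ with $e^{i\vartheta}$ single-valued.

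The pair $(fe^{i\vartheta},A)$ has $\int\mathcal E=\int|b|^2\le C\lambda$. Comparing a minimizer with it, by Proposition 7 and (7), gives $\int\mathcal E\le C$ for the minimizer. Rescaled, this is the $L^2$ estimate in (2).

**Step 2: $|\psi|$ and $B$ are uniformly $C^{1/2}$.** By Step 1, $\nabla_A\psi$ and $B$ are bounded in $L^2$ on every ball of radius $4$. Choose a gauge on such a ball with $\|A\|_{H^1}\le C$, so $\|A\|_{L^6}\le C$. The equation for $\psi$ is a weak Neumann problem

$$
\int_\Omega\nabla\psi\cdot\nabla\bar\xi=\int_\Omega V_1\cdot\nabla\bar\xi+V_0\bar\xi,
$$

with $|V_1|\le C(1+|A|)$ and $|V_0|\le C(1+|A|)(1+|A|+|\nabla\psi|)$.

Thus $V_1\in L^6$ and $V_0\in L^{3/2}$. The standard local $W^{1,p}$ estimate bounds $\nabla\psi$ in $L^3$ on a smaller ball. Then $V_0\in L^2$, and a second application bounds $\nabla\psi$ in $L^6$.

The equation for $A$ is

$$
\operatorname{curl}(B-B^{\rm in})=\mathbf 1_\Omega\, j(\psi,A)+\big(1-|\psi|^2\gamma(|\psi|^2)\big)K.
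$$

With $\operatorname{div}B=0$, it bounds $B$ locally in $W^{1,6}$. Morrey's inequality proves the claim.

In particular, each point with $|u|\le\frac12$ contributes a fixed amount to $\int\sigma^2$ within unit distance. By Step 1, the set $\{|u|\le\frac12\}$ is covered by a bounded number of balls of radius $2$.

**Step 3: hole-filling.** We work in a coordinate ball $\mathbb B_R$ of one of two kinds:

- a Euclidean ball contained in $\Omega$ or in $\Omega^+$;
- a smooth 2-bi-Lipschitz chart centred on $\Gamma$, with $R=r_0/\lambda$ for a fixed small $r_0$, in which $\Omega$ is the upper half-ball.

We transport $a$ as a 1-form and $b$ as a 2-form. This preserves $\operatorname{curl}a=b$ and $\operatorname{div}b=0$, and changes norms by bounded factors.

Let $\Phi(r)$ be the integral of $\mathcal E$ over the region corresponding to $\mathbb B_r$. Let $1\le r\le R/2$ and $S=\mathbb B_{2r}\setminus\overline{\mathbb B}_r$. We claim that if $|u|>\frac12$ on $S\cap\Omega$, then

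$$
\Phi(r)\le2^{-s_0}\Phi(2r)+C\lambda^2r^2\tag{9}
$$

for a fixed $s_0\in(0,1]$.

The set $S\cap\Omega$ is empty, a shell or a half-shell, so it is simply connected. On it write $u=|u|e^{i\vartheta}$ and $v=a-\nabla\vartheta$. Then $\operatorname{curl}v=b$ and $|v|\le2|\nabla_au|$.

The field $b$ has zero flux through spheres. So $b=\operatorname{curl}z$ on $S$ with $\|z\|_{L^2(S)}\le Cr\|b\|_{L^2(S)}$, by [16, Ch. I, Thm. 3.4] and scaling. On $S\cap\Omega$ we have $v-z=\nabla\zeta$. Extend $\zeta$ to $S$ by even reflection in the half-shell case, and take $\zeta=0$ in the empty case. Then $z+\nabla\zeta$ extends $v$ to $S$, with

$$
\operatorname{curl}v=b,\qquad\int_S|v|^2\le Cr^2\int_S\mathcal E.
$$

Take a radial cutoff $0\le\eta\le1$ that vanishes near $\overline{\mathbb B}_r$, equals $1$ near $\partial\mathbb B_{2r}$, and has $|\nabla\eta|\le C/r$. The field $\operatorname{curl}(\eta v)-b$ is divergence-free and compactly supported in $\mathbb B_{2r}$. Hence it equals $\operatorname{curl}z'$ for some $z'\in H^1$ compactly supported there. (Take the Biot–Savart potential and subtract a gradient, using that the exterior of a ball is simply connected.)

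On $\mathbb B_{2r}\cap\Omega$ the field $a+z'-\eta v$ is curl-free. Write it as $\nabla\vartheta'$, with $\vartheta'=\vartheta$ near $\partial\mathbb B_{2r}$. Define

$$
A'=A+z',\qquad\psi'=f\,\big(1+\eta(|u|-1)\big)e^{i\vartheta'}.
$$

This pair agrees with $(\psi,A)$ near $\partial\mathbb B_{2r}$, so it extends to an admissible competitor with $|\psi'|\le1$. Its excess $\mathcal E'$ vanishes on $\mathbb B_r$, and $\mathcal E'\le C(\mathcal E+r^{-2}|v|^2)$ on $S$. Minimality, Proposition 7 and (7) now give

$$
\Phi(2r)\le C\big(\Phi(2r)-\Phi(r)\big)+C\lambda^2r^2,
$$

which implies (9).

**Step 4: conclusion.** By Step 2, the hypothesis of (9) fails for only a bounded number of dyadic shells. For those we use $\Phi(r)\le\Phi(2r)$. Iteration gives

$$
\Phi(r)\le C(r/R)^{s_0}(1+\lambda^2R^2),\qquad1\le r\le R.
$$

If $\operatorname{dist}(x,\Gamma)\ge\lambda^{-1/2}$, use the ball centred at $x$ with $R=\lambda^{-1/2}$ and $r=1$. Otherwise use the chart at $\pi(x)$ with $r=4\lambda^{-1/2}$. In both cases

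$$
\int_{\mathbb B(x,1)}\mathcal E\le C\lambda^{s_0/2}.
$$

The field $B^*$ is within $O(\lambda)$ of the uniformly Lipschitz field equal to $-\chi\ell_h'\mathbf h$ in $\Omega$ and to $B_0$ in $\Omega^+$. Interpolating with the Hölder bounds of Step 2 gives $\|\sigma\|_\infty+\|b\|_\infty\le C\lambda^s$ for some $s>0$. Since $f^2\ge\frac79>\frac34$, this proves (2). ∎

**Proof of Theorem 2.** Take a minimizer $(\psi,A)$ of $G^K$. It satisfies (2). On the stated class, the bracket in the definition of $G^K$ changes only by the gradient of a single-valued function. Since $K$ is divergence-free and compactly supported, $G-G^K$ is constant on that class. So $(\psi,A)$ minimizes $G$ there, and in particular solves the Ginzburg–Landau equations. ∎

**Proof of Theorem 1(a).** Lemma 6 allows $K=0$. Then $G^K=G$, and Proposition 8 gives (2).

For uniqueness, let $g=0$ and let $(f_1e^{i\vartheta},A_1)$ be a minimizer, with field $B_1$. Put $A_1^*=A_1-\nabla\vartheta$ in $\Omega$. In the simply connected set $\Omega^+$ we have $B_1-B_0=\nabla\zeta$ with $|\nabla\zeta|\le C\lambda^s$. Extend $\zeta$ to $\Omega$ with Lipschitz constant $O(\lambda^s)$. Put $H_1=H+\nabla\zeta$ and $W_1=H_1-B_1$.

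Then $W_1=0$ in $\Omega^+$, and the Ginzburg–Landau equations read, weakly,

$$
\operatorname{curl}W_1=f_1^2A_1^*\mathbf 1_\Omega,\qquad\Delta f_1=|A_1^*|^2f_1-2c^2f_1(1-f_1^2),\qquad\partial_nf_1=0.
$$

So the computation in Proposition 7 applies to $(f_1,A_1^*,B_1,H_1,W_1)$, with the same $P$ and with all three residuals zero.

By (2), $f_1-f$ and $W_1-W$ are uniformly $O(\lambda^s)$. The pointwise lower bound for $Q$ involves no derivatives of $f$ or $W$, so it persists. Thus for $|\psi|\le1$,

$$
G(\psi,A)-\min G\ge C^{-1}\int\mathcal E_1,
$$

where $\mathcal E_1$ is the excess relative to the chosen minimizer. It vanishes only on the gauge orbit of that minimizer. ∎

## 5. Proofs of Theorems 3 and 1(b)

We return to the original variables. Let $\Psi(B)=|B|^2+c^2-(c-|B|)_+^2$. This equals $2c|B|$ for $|B|\le c$ and $|B|^2+c^2$ otherwise. Elementary calculus gives

$$
\Psi(B)=\sup_V\big[2V\cdot B-(|V|^2-c^2)_+\big]=\min_{0\le\sigma\le1}\big[c^2\sigma+|B|^2/\sigma\big],\tag{10}
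$$

with the convention $0/0=0$. The minimum is attained only at $\sigma=\min(1,|B|/c)$.

**Upper bound.** Suppose $B$ vanishes on a finite disjoint union $S$ of convex open subsets of $\Omega$. On $S$ write $A=\nabla\vartheta$, and take $\psi=\chi e^{i\vartheta/\lambda^2}$ with $\chi\in C_c^\infty(S)$. Letting $\lambda\to0$ and then $\chi\uparrow\mathbf 1_S$ gives

$$
\limsup_{\lambda\to0}\min G_\lambda\le\int|B-B^{\rm in}|^2+c^2|\Omega\setminus S|.\tag{11}
$$

A standard lamination approximates any value $\mathcal G(B)$ by such right-hand sides. Since $\mathcal G$ is continuous in $L^2$, we may take $B$ smooth.

We may further make $B$ constant on finitely many disjoint cubes that nearly fill $\Omega$. Indeed, on a cube of side $r$ and centre $x_0$ we have $B-B(x_0)=\operatorname{curl}z$ with $|z|\le Cr^2$. Subtract $\operatorname{curl}(\chi z)$, where $\chi$ is cut off over a distance $r^{3/2}$. This changes $B$ by $O(r^{1/2})$.

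Leave the cubes with $|B|\ge c$ unchanged. On each other cube write $B=\rho c\,\mathbf e$ with $|\mathbf e|=1$ and $0\le\rho<1$, and choose a unit vector $\xi\perp\mathbf e$. Let $\zeta$ be 1-periodic with $\zeta'=\mathbf 1_{(0,\rho)}-\rho$ on $(0,1)$. Add to $B$ the field

$$
\operatorname{curl}\big(\chi\,cN^{-1}\zeta(N\xi\cdot x)\,\mathbf e\times\xi\big),
$$

where the cutoff $\chi$ equals $1$ on a subcube of nearly full volume.

On that subcube the new field equals $c\mathbf e$ on slabs of asymptotic volume fraction $\rho$. It vanishes on the remaining slabs, which we put in $S$. As $N\to\infty$ the new field tends weakly to $B$, and the mean of its square plus $c^2\mathbf 1_{\Omega\setminus S}$ tends to $2c^2\rho=\Psi(B)$. The leftover set has arbitrarily small volume and carries bounded fields. So (11) gives $\limsup\min G_\lambda\le\inf\mathcal G$.

**Lower bound.** Take minimizers and pass to a subsequence with $B-B_*\rightharpoonup0$. Put $D\psi=\lambda\nabla\psi-i\lambda^{-1}A\psi$ and $\sigma=1-|\psi|^2\in[0,1]$. Identity (8), applied to $(\psi,A)$, shows that $\mu=B+\lambda\operatorname{curl}\operatorname{Im}(\bar\psi D\psi)$ satisfies

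$$
|\mu-\sigma B|\le|D\psi|^2.\tag{12}
$$

So $\mu$ is bounded in $L^1(\Omega)$, and it tends to $B_*$ in distributions.

For $V\in C_c(\Omega;\mathbb R^3)$ put $W=V\min(1,c/|V|)$. Then

$$
\begin{aligned}
2W\cdot\mu+2(V-W)\cdot B&\le2c|D\psi|^2+|B|^2+|\sigma W+V-W|^2\\
&\le2c|D\psi|^2+|B|^2+c^2\sigma^2+(|V|^2-c^2)_+ .
\end{aligned}
$$

Integrate, let $\lambda\to0$, and take the supremum over $V$. By (10),

$$
\liminf\int_\Omega\big[2c|D\psi|^2+c^2\sigma^2+|B|^2\big]\ge\int_\Omega\Psi(B_*).
$$

The remaining terms of $G_\lambda$ are $(1-2c)\int|D\psi|^2$, the exterior energy, and a term affine in $B$. The last two are weakly lower semicontinuous. Together with the upper bound, this shows that $B_*$ minimizes $\mathcal G$ and that the minima converge. Because $2c<1$, it also shows that

$$
\int_\Omega|D\psi|^2\to0,\qquad\int_\Omega(c^2\sigma^2+|B|^2)\to\int_\Omega\Psi(B_*).
$$

**The normal fraction.** Varying $\psi$ by real multiples gives $\int|D\psi|^2=2c^2\int\sigma(1-\sigma)$. Hence, along a further subsequence, $\sigma$, $\sigma^2$ and $\mathbf 1_{\{|\psi|<1/2\}}$ have the same weak limit $\sigma_*$. By (12), $\sigma B\rightharpoonup B_*$ in $L^2(\Omega)$.

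For bounded $V$ we have $|B|^2\ge2\sigma B\cdot V-\sigma|V|^2$. Passing to the limit and optimizing in $V$ gives

$$
\int_\Omega\Psi(B_*)\ge\int_\Omega\big(c^2\sigma_*+|B_*|^2/\sigma_*\big).
$$

By (10), $\sigma_*=\min(1,|B_*|/c)$. This proves Theorem 3. ∎

**Proof of Theorem 1(b).** By Theorem 3 it suffices to show that no minimizer of $\mathcal G$ vanishes in $\Omega$. Among fields that vanish there, the unique minimizer is $B_0$ with $I=0$, because $B_0-B^{\rm in}$ is a gradient in $\Omega^+$.

Extend $\varphi$ smoothly into $\Omega$. The field equal to $\nabla\varphi-B^{\rm in}$ in $\Omega$ and to $B_0-B^{\rm in}$ in $\Omega^+$ is a gradient on $\mathbb R^3$. So for divergence-free $Z\in C_c^\infty$ and $r\downarrow0$,

$$
\mathcal G(B_0+rZ)-\mathcal G(B_0)=2r\int_\Omega\big(c|Z|-\nabla\varphi\cdot Z\big)+O(r^2).
$$

Since $M>c$, there is a path through $\Omega$ from some $y\in\Gamma$ to some $x\in\Gamma$ whose length $L$ satisfies $cL<\varphi(x)-\varphi(y)$. Close it by a path through $\Omega^+$. Let $Z$ be a mollification of the tangent measure of this loop. As the mollification scale tends to zero, the upper limit of the integral is at most $cL-\varphi(x)+\varphi(y)<0$. So $B_0$ does not minimize $\mathcal G$. ∎

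## 6. The two thresholds

Let the applied field be a unit vector $\mathbf e$, and let $I=0$. For an ellipsoid with principal axis $\mathbf e$ and demagnetizing factor $N$, one has $\varphi=x\cdot\mathbf e/(1-N)$. So $M=\max_\Gamma|B_0|=1/(1-N)$. Theorem 1 then proves the classical critical field $(1-N)H_c$, which is $\frac23H_c$ for a ball. Flat samples behave differently.

**Proposition 9.** *Among smooth convex bodies in a uniform field, $M/\max_\Gamma|B_0|$ is unbounded.*

*Proof.* Let $\Sigma\subset\{x_1<1\}\subset\mathbb R^2$ be a smooth convex domain that coincides with the strip $|x_2|<1$ for $x_1\le0$. In cylindrical coordinates about $\mathbf e$, let

$$
\Omega_\varepsilon=\{(r-1,z)\in\varepsilon\Sigma\}.
$$

This is a thin disc with a rounded rim.

The field $B_0$ is the $L^2$-nearest point to $\mathbf e$ among divergence-free fields vanishing in $\Omega_\varepsilon$. These affine spaces increase as $\varepsilon\downarrow0$, so $B_0-\mathbf e$ converges strongly in $L^2$. The limit of $B_0$ has zero normal trace on the unit disc, so it is not $\mathbf e$.

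Let $\tilde\varphi$ be the extension used in Lemma 6. Orthogonality of gradients and divergence-free fields gives

$$
\|B_0-\mathbf e\|_{L^2(\mathbb R^3)}^2=\int_{\Omega_\varepsilon}\nabla\tilde\varphi\cdot\mathbf e\le M|\Omega_\varepsilon|.
$$

Hence $M\ge1/(C\varepsilon)$.

At boundary points with $r\le\frac12$, reflection across the flat face gives $|B_0|\le C$. At any other boundary point $x$, the local Neumann estimate at scale $\varepsilon$ and rotational symmetry give

$$
|B_0(x)|^2\le C\varepsilon^{-3}\int_{\mathbb B(x,\varepsilon)}|B_0|^2\le C\varepsilon^{-2}\int_T|B_0|^2,
$$

where $T$ is the solid torus swept out by the ball. Since $|T|=O(\varepsilon^2)$, strong convergence makes the last integral $o(1)$, uniformly in $x$. Thus $\max_\Gamma|B_0|=o(1/\varepsilon)$. ∎

## References

1. C. L. Epstein, M. Rachh, *Debye source representations for type-I superconductors, I*, arXiv:2105.12246.
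2. C. L. Epstein, M. Rachh, Y. Wang, *Type-I superconductors in the limit as the London penetration depth goes to 0*, arXiv:2502.18809.
3. S. Baldo, R. Jerrard, G. Orlandi, H. M. Soner, *Vortex density models for superconductivity and superfluidity*, Comm. Math. Phys. 318 (2013).
4. C. Román, *On the first critical field in the 3D Ginzburg–Landau model of superconductivity*, arXiv:1802.09390.
5. C. Román, E. Sandier, S. Serfaty, *Bounded vorticity for the 3D Ginzburg–Landau model and an isoflux problem*, Proc. London Math. Soc. 126 (2023).
6. C. Román, *Metastability of the Meissner state in the three-dimensional Ginzburg–Landau model with pinning*, arXiv:2611.00398.
7. C. Bolley, B. Helffer, *Proof of the De Gennes formula for the superheating field in the weak κ limit*, Ann. Inst. H. Poincaré Anal. Non Linéaire 14 (1997).
8. R. Choksi, R. V. Kohn, F. Otto, J. Nonlinear Sci. 14 (2004); R. Choksi, S. Conti, R. V. Kohn, F. Otto, Comm. Pure Appl. Math. 61 (2008).
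9. S. Conti, F. Otto, S. Serfaty, *Branched microstructures in the Ginzburg–Landau model of type-I superconductors*, arXiv:1507.00836.
10. S. Jimbo, Y. Morita, SIAM J. Math. Anal. 27 (1996); J. Rubinstein, P. Sternberg, Comm. Math. Phys. 179 (1996).
11. M. Tinkham, *Introduction to Superconductivity*, 2nd ed., McGraw-Hill, 1996.
12. R. Prozorov, *Equilibrium topology of the intermediate state in type-I superconductors of different shapes*, Phys. Rev. Lett. 98 (2007), 257001.
13. L. Lassoued, P. Mironescu, *Ginzburg–Landau type energy with discontinuous constraint*, J. Anal. Math. 77 (1999).
14. E. B. Bogomolny, *The stability of classical solutions*, Sov. J. Nucl. Phys. 24 (1976).
15. K.-O. Widman, *Hölder continuity of solutions of elliptic systems*, Manuscripta Math. 5 (1971).
16. V. Girault, P.-A. Raviart, *Finite Element Methods for Navier–Stokes Equations*, Springer, 1986.
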